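\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
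\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{qn}[thm]{Question}

\begin{document}

\title[Congruences for correspondences]{Congruences for correspondences on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a very general abelian variety of dimension $g$ and type $(1,\dots,1,d)$, every self-correspondence acts on $1$-forms and on $p$-forms by integers congruent modulo $p$, for each prime $p<g$ dividing $d$. For $d=(g-1)!$, this determines exactly the primes at which the Fourier transform and the Künneth projectors fail to be integrally algebraic. We deduce that some abelian threefolds are not direct factors of Jacobians, that integral Weil classes need not be algebraic, and that the $p$-adic integral Tate conjecture fails for supersingular abelian varieties. The obstruction is a differential in the coherent cohomology of a Moret-Bailly family over $\bP^p$.
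\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $A$ be a complex abelian variety of dimension $g$, with dual $\hat A$, and let $\ell\in CH^1(A\times\hat A)$ be the class of the normalised Poincaré bundle. The Fourier transform $e^\ell$ of Beauville \cite{beauville} and the Künneth projectors $\pi^i\in H^{2g}(A\times A,\Z)$ are integral in cohomology, and algebraic with rational coefficients. Kahn has shown that they lift to integral étale Chow groups, the former up to $2$-torsion \cite[Cor.~1.3, Th.~1.7]{kahn}, and he asks when such étale classes are algebraic \cite[Question~1.11]{kahn}.

Let $p$ be a prime. Say that a cohomology class is \emph{algebraic at $p$} if a prime-to-$p$ multiple of it is the class of an algebraic cycle. Consider the following properties of $A$:
\begin{itemize}
\item[$(F_p)$] $e^\ell\in CH^*(A\times \hat A)\otimes\Q$ comes from $CH^*(A\times\hat A)\otimes\Z_{(p)}$;
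\item[$(J_p)$] a prime-to-$p$ multiple of $1_A$ factors through a product of Jacobians;
\item[$(K_p)$] $\pi^1$ is algebraic at $p$.
\end{itemize}
Then $(F_p)\Rightarrow(J_p)\Rightarrow(K_p)$, essentially by \cite{voisin}; see Lemma \ref{l:impl}. All three hold for $p>2g$. Positive results on integral Fourier transforms are found in \cite{mo-po,BG,hasan}.

In the other direction, Engel, de Gaay Fortman and Schreieder disproved the integral Hodge conjecture for curve classes on a very general principally polarised $A$ with $g\ge4$ \cite{EGS}: this means that $(J_2)$ fails. After the case $p=3$, $g=6$ \cite{EGS2}, Engel and Schreieder showed that $(J_p)$ fails for all $p\le g/2$ \cite[Th.~1.1]{ES}. These proofs go through multivariable Mumford degenerations and matroids. They do not address the weakest property $(K_p)$. Voisin calls $A$ \emph{split} if $\pi^1$ is algebraic, and leaves open whether a split abelian variety is a direct factor of a product of Jacobians \cite[\S1]{voisin}.

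Suppose now that $A$ is very general among abelian varieties with a polarisation of type $(1,\dots,1,d)$. A correspondence $\Gamma\in CH^g(A\times A)$ then acts on $H^i(A,\sO_A)$, and on holomorphic $i$-forms, by an integer $m_i(\Gamma)$. For the graph of multiplication by $n$ we have $m_i=n^i$. Our main result says that Fermat's little theorem holds for every $\Gamma$.

\begin{thm}\label{t1}
Let $A$ be very general of dimension $g$ and type $(1,\dots,1,d)$, and let $p$ be a prime dividing $d$. For any $\Gamma\in CH^g(A\times A)$,
\[m_i(\Gamma)\equiv m_{i+p-1}(\Gamma)\pmod p\qquad\text{for } 1\le i\le g-p.\]
\end{thm}

There are no other linear relations modulo $p$ between $m_0,\dots,m_{g-1}$, as the graphs of multiplications show.

\begin{cor}\label{c1}
Let $A$ be as in Theorem \ref{t1}.\\
a) If $p<g$ and $p\mid d$, then $(F_p)$, $(J_p)$ and $(K_p)$ all fail.\\
b) If $p\ge g$ and $p\nmid d$, they all hold.\\
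In particular, for $d=(g-1)!$, each of them holds if and only if $p\ge g$.
\end{cor}

Part b) is elementary; it is there to show that a) is sharp. Thus every prime dividing $(g-1)!$ must be inverted in order to have a Fourier transform, or a Künneth decomposition, in the Chow motives of all abelian varieties of dimension $g$. In particular, the projector which defines the étale motive $h^1$ in \cite[Cor.~1.8]{kahn} is in general not algebraic.

The first case is $g=3$, $p=2$: \emph{a very general abelian threefold of type $(1,1,2)$ is not split, and is not a direct factor of any product of Jacobians}. Yet it is isogenous to a Jacobian, and it satisfies the integral Hodge conjecture \cite{grabowski}. This conjecture fails for its square.

\subsection*{Combinations of Künneth projectors}
In \cite[\S2.1]{voisin}, Voisin suggests that, for a polarisation of sufficiently divisible degree, the only algebraic classes in the lattice $L=\bigoplus_k\Z\pi^k$ may be those of the sublattice $L'$ spanned by the graphs of multiplications and their transposes. We confirm this modulo $p$ in a large range.

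\begin{cor}\label{c2}
In Theorem \ref{t1}, suppose that $3p+2\le 2g$. Then every algebraic class in $L$ belongs to $L'+pL$.
\end{cor}

\subsection*{Weil classes}
Let $K$ be an imaginary quadratic field. An abelian variety $X$ of dimension $2g$ with an action of $K$ is of Weil type if both embeddings of $K$ occur $g$ times in $\Lie X$. The elements of $\Lambda^{2g}_KH^1(X,\Q)\subset H^{2g}(X,\Q)$ are then Hodge classes, the Weil classes. Markman proved that they are rationally algebraic on fourfolds and on split sixfolds \cite{markman}. Integrally, we have:

\begin{cor}\label{c3}
For any $K$ and any $g\ge3$, there is an abelian variety of dimension $2g$, of Weil type for $K$, with an integral Weil class which is not algebraic at any prime $p<g$ that is inert or ramified in $K$.
\end{cor}

By specialisation, the same holds for the very general member of its family of Weil type. For example, we get non-algebraic integral Weil classes on sixfolds for $\Q(\sqrt{-1})$ and $\Q(\sqrt{-3})$.

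\subsection*{Universal $0$-cycles}
A smooth projective variety $Y$ with Albanese variety $A$ has a \emph{universal $0$-cycle} if some element of $CH^{\dim Y}(A\times Y)$ induces the identity of $A$. Colliot-Thélène asked whether Brauer-Severi varieties over abelian varieties always have one, see \cite[Question~1.5]{voisin}.

\begin{cor}\label{c4}
Let $A$ be as in Corollary \ref{c1} a).\\
a) Let $Y$ be smooth projective of dimension $<p$, with Albanese variety $A$. If an element of $CH^{\dim Y}(A\times Y)$ induces multiplication by $n$ on $A$, then $p\mid n$. For $p\ge3$, this applies to all smooth complete intersection surfaces of ample divisors in $A$.\\
b) If $dg$ is even, some Brauer-Severi variety over $A$ has no universal $0$-cycle.
\end{cor}

\subsection*{Characteristic $p$}
The results of \cite{kahn} in positive characteristic require inverting the characteristic, and \cite[\S B.1]{kahn} asks what happens otherwise. For ordinary Chow groups, this prime is already an obstruction in the supersingular case.

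\begin{thm}\label{t2}
Let $p$ be any prime and $g=p+1$. There is a supersingular abelian variety $X$ of dimension $g$ over $\overline{\F_p(t_1,\dots,t_p)}$ such that\\
a) no prime-to-$p$ multiple of $1_X$ factors through a product of Jacobians;\\
b) the integral crystalline class $\ell^{2g-1}/(2g-1)!$ on $X\times\hat X$ is not a $\Z_p$-linear combination of classes of curves.
\end{thm}

Since $\ell^{2g-1}$ is algebraic, b) contradicts the $p$-adic integral Tate conjecture for $1$-cycles.

\subsection*{The method}
Everything is deduced from characteristic $p$, and the abelian varieties never degenerate. We construct an abelian scheme $f:\sX\to\bP^p$ for which $Rf_*\sO$ has a nonzero Leray differential from degree $p$ to degree $1$ (\S\ref{s:family}). A correspondence on the geometric generic fibre spreads out over an alteration of $\bP^p$, where it acts on $Rf_*\sO$ (\S\ref{s:trace}). The differential survives any alteration, so the two eigenvalues are equal (\S\ref{s:charp}). Then we lift to characteristic $0$ (\S\ref{s:lift}).

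Three ingredients come from elsewhere. The families generalise Moret-Bailly's pencil \cite{MB}; their duals were studied by Rössler and Schröer \cite{RS}. The idea of looking for an extension between degrees $p$ and $1$ in the cohomology of an abelian scheme comes from Petrov \cite{petrov}, who found one for abelian schemes with a group action. Finally, the survival under alterations is a case of a theorem of Bhatt \cite{bhatt}. We reprove the little we need of these.

The method only gives information modulo $p$, and it does not improve \cite{ES} for principal polarisations: see Remark \ref{r:ppav} and the appendix.

\section{Traces of perfect complexes}\label{s:trace}

We need an action of correspondences on the cohomology of $\sO$ which commutes with base change, in equal and in mixed characteristic. Over a perfect field, Chow correspondences act by \cite{CR}. Here it is simpler to let perfect complexes act. All functors in this section are derived.

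Let $T$ be a Noetherian scheme and let $f_X:X\to T$, $f_Y:Y\to T$ be smooth and projective. Write $K_X=Rf_{X*}\sO_X$ and $K_Y=Rf_{Y*}\sO_Y$. Let $\sE$ be a perfect complex on $X\times_TY$; then $\sF=Rp_{1*}\sE$ is perfect on $X$. The counit $f_Y^*K_Y\to\sO_Y$ gives a morphism $p_1^*f_X^*K_Y\otimes\sE\to\sE$, hence $f_X^*K_Y\otimes\sF\to\sF$ by the projection formula. Transposing and taking the trace, we get
\[f_X^*K_Y\to\sF^\vee\otimes\sF\to\sO_X,\]
hence by adjunction a morphism in $D(T)$
\[t_\sE:K_Y\to K_X.\]

If $T$ is the spectrum of a field, a class $a\in H^i(Y,\sO)$ defines an element of $\Ext^i(\sF,\sF)$, and $t_\sE(a)\in H^i(X,\sO)$ is its trace.

\begin{lemma}\label{l:formal}
a) The formation of $t_\sE$ commutes with any Noetherian base change $T'\to T$.\\
b) We have $t_{\sE\oplus\sE'}=t_\sE+t_{\sE'}$ and $t_{\sE[1]}=-t_\sE$.\\
c) For morphisms $v:X'\to X$ and $u:Y\to Y'$ of smooth projective $T$-schemes, $t_{(v\times1)^*\sE}=v^*\circ t_\sE$ and $t_{(1\times u)_*\sE}=t_\sE\circ u^*$.
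\end{lemma}

\begin{proof}
Since $X$ and $Y$ are flat over $T$, derived base change holds for $f_X$, $f_Y$ and $p_1$. The trace commutes with pull-back. This gives a) and the first formula of c); the second one is the projection formula. Finally, b) is a standard property of the trace.
\end{proof}

For $\Gamma\in CH^{\dim Y}(X\times Y)$, we write $\Gamma^*(a)=p_{1*}(\Gamma\cdot p_2^*a)$.

\begin{lemma}\label{l:cycle}
Let $X,Y$ be connected smooth projective complex varieties and $\Gamma\in CH^{\dim Y}(X\times Y)$. There is a perfect complex $\sE$ such that $t_\sE=\Gamma^*$ on $H^*(Y,\sO)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:formal} b), we may assume that $\Gamma$ is a subvariety. Let $Z$ be a resolution of $\Gamma$, with projections $h:Z\to X$ and $u:Z\to Y$. Then $\dim Z=\dim X$ and $\Gamma^*=h_*u^*$. If $h$ is not surjective, the image of $h_*$ is supported on a divisor, so it has no component of type $(0,i)$, and we take $\sE=0$.

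Otherwise, take $\sE=R(h,u)_*\sO_Z$, so that $\sF=Rh_*\sO_Z$. The action of $H^*(Y,\sO)$ on $\sF$ factors through the multiplication of $\sF$. Hence $t_\sE=\tau\circ u^*$, where $\tau:Rh_*\sO_Z\to\sO_X$ is the trace of this multiplication. The Gysin map $h_*$ on $H^*(Z,\sO)$ is also induced by a morphism $\tau':Rh_*\sO_Z\to\sO_X$. By Grothendieck duality,
\[\Hom(Rh_*\sO_Z,\sO_X)=H^0(Z,\omega_{Z/X}),\]
so such a morphism is determined by its restriction to a dense open subset of $X$. Where $h$ is finite étale, $\tau$ and $\tau'$ are both the usual trace. Hence $\tau=\tau'$.
\end{proof}

\begin{lemma}\label{l:jac}
Let $X$ be an abelian variety over an algebraically closed field, and let $\psi$ be an endomorphism of $X$ which factors through a product of Jacobians. There is a perfect complex $\sE$ on $X\times X$ such that $t_\sE=\psi^*$ on $H^1(X,\sO)$ and $t_\sE=0$ on $H^i(X,\sO)$ for $i\ge2$.
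\end{lemma}

\begin{proof}
By additivity, we may assume that $\psi=u\circ v$ factors through the Jacobian $J$ of a single curve $C$. Let $\iota:C\to J$ be an Abel-Jacobi map and $\sP$ a Poincaré bundle on $J\times C$. The trace is the derivative of the determinant, so $t_\sP:H^1(C,\sO)\to H^1(J,\sO)$ is, up to sign, the differential of
\[\Pic^0(C)\to\Pic^0(J),\quad M\mapsto\det Rp_{1*}(\sP\otimes p_2^*M)\otimes(\det Rp_{1*}\sP)^{-1}.\]

This homomorphism sends $\sO(x-y)$ to $\sP_{|J\times x}\otimes\sP_{|J\times y}^{-1}$, so it is inverse to $\iota^*$. By Lemma \ref{l:formal} c), the complex $(v\times1)^*(1\times u\iota)_*\sP$, or its shift, has the required action on $H^1$. Its action on $H^i$ factors through $H^i(C,\sO)$, which is $0$ for $i\ge2$.
\end{proof}

\section{A family over $\bP^p$}\label{s:family}

Let $k=\bar\F_p$, let $E$ be a supersingular elliptic curve over $k$, and put $B=E^{p+1}$. We identify powers of $E$ with their duals by the product polarisation. Let $P\simeq\bP^p$ be the space of lines in $\Lie B$.

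The bracket and the $p$-th power operation of $\Lie B$ are zero. Hence the tautological subbundle $\sO(-1)\subset\Lie B\otimes\sO_P$ is the Lie algebra of a finite flat subgroup scheme $G\subset B\times P$ of height $1$ and order $p$. Let
\[a:B\times P\to\sY=(B\times P)/G\]
be the quotient isogeny. We write $f:\sX\to P$ for the abelian scheme dual to $\sY$, and $q:\sX\to B\times P$ for the isogeny dual to $a$. Put
\[V=R^1f_*\sO_\sX=\Lie\sY,\qquad N=(\Lie B\otimes\sO_P)/\sO(-1)=T_P(-1).\]
Thus $R^jf_*\sO_\sX=\Lambda^jV$, while $N$ has rank $p$ and determinant $\sO(1)$.

\begin{lemma}\label{l:family}
a) (cf. \cite{MB}, \cite[\S3]{RS}) There is an exact sequence
\[0\to N\to V\to\sO(-p)\to0.\]
b) We have $H^n(\sX,f^*\sO(-1))=0$ for all $n$.
\end{lemma}

\begin{proof}
a) The relative Frobenius of $B\times P$ factors as $b\circ a$, where $b:\sY\to B^{(p)}\times P$. Then $a^{(p)}\circ b$ is the relative Frobenius of $\sY$. So $db\circ da=0$, and $db$ takes values in $\Ker da^{(p)}=F_P^*\sO(-1)=\sO(-p)$. We get a complex of vector bundles
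\[0\to\sO(-1)\to\Lie B\otimes\sO_P\xrightarrow{da}V\xrightarrow{db}\sO(-p)\to0.\]

At each point of $P$, the map $da$ has rank $p$. The kernel of $b$ has height $1$ and order $p^p$, so $db$ has rank $1$. Thus the complex is exact on fibres, hence exact.

b) The morphism $q$ is a torsor under the Cartier dual $G^D$. The affine algebra of $G^D$ is the restricted enveloping algebra of $\sO(-1)$, namely $\bigoplus_{i=0}^{p-1}\sO(-i)$, in which $\sO(-1)$ is primitive. Its filtration by the degree is stable under translations, which act trivially on the graded pieces. Twisting by the torsor, we get a filtration of $q_*\sO_\sX$ with graded pieces $\sO_B\boxtimes\sO(-i)$ for $0\le i\le p-1$. It remains to note that $\sO(-1),\dots,\sO(-p)$ have no cohomology on $\bP^p$.
\end{proof}

\begin{prop}\label{p:diff}
In the Leray spectral sequence
\[E_2^{r,j}=H^r(P,\Lambda^jV(-1))\Rightarrow H^{r+j}(\sX,f^*\sO(-1)),\]
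the only nonzero terms are $E_2^{0,p}\simeq k$ and $E_2^{p,1}\simeq k$, and $d_p:E_p^{0,p}\to E_p^{p,1}$ is an isomorphism.
\end{prop}

\begin{proof}
We have $\Lambda^jN\simeq\Omega_P^{p-j}(p-j+1)$. By Lemma \ref{l:family} a), there are exact sequences
\[0\to\Omega_P^{p-j}(p-j)\to\Lambda^jV(-1)\to\Omega_P^{p-j+1}(1-j)\to0.\]

Bott's formula holds in any characteristic \cite[Exp.~XI, Th.~1.1]{sga7}. It says that $H^r(\bP^p,\Omega^s(t))=0$ except in the following cases: $r=0$ and $t>s$; $r=s$ and $t=0$; $r=p$ and $t<s-p$.

For the left hand term $t=s$, and for the right hand term $t=s-p\le 0$. So either term has cohomology only when $t=0$. The left hand term contributes $H^0(\sO)=k$ for $j=p$, and the right hand term contributes $H^p(\Omega^p)=k$ for $j=1$. The abutment is $0$ by Lemma \ref{l:family} b), so these two terms must cancel.
\end{proof}

\section{The congruence in characteristic $p$}\label{s:charp}

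The following lemma is a special case of the results of \cite{bhatt}. The proof is the usual Frobenius argument from tight closure theory.

\begin{lemma}\label{l:split}
Let $h:S\to\bP^n_k$ be a proper surjective morphism, with $S$ integral. Then $\sO\to Rh_*\sO_S$ has a retraction in $D(\bP^n_k)$.
\end{lemma}

\begin{proof}
By Serre duality, it suffices to show that the generator $\xi=(x_0\cdots x_n)^{-1}$ of $H^n(\bP^n,\sO(-n-1))$ has nonzero pull-back to $S$.

A retraction exists at the generic point of $\bP^n$. So, if $\sH$ is the $0$-th cohomology sheaf of the dual of $Rh_*\sO_S$, the map $\sH\to\sO$ is nonzero. For $e\gg0$, the sheaf $\sH(e)$ is generated by global sections, and these are the morphisms $Rh_*\sO_S\to\sO(e)$ by Serre vanishing. Hence one such morphism restricts on $\sO$ to a nonzero form $c$ of degree $e$. It follows that $c$ kills every class in $H^n(\bP^n,\sO(t))$ whose pull-back to $S$ vanishes, for any $t$.

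If $h^*\xi=0$, the Frobenius iterates $(x_0\cdots x_n)^{-p^r}$ also pull back to $0$, so they are killed by $c$. This means that $c\in(x_0^{p^r},\dots,x_n^{p^r})$, which is absurd for $p^r>e$.
\end{proof}

Let $g\ge p+1$. For a field extension $\Omega$ of $k(P)$, put
\[X_\Omega=(\sX\times E^{g-p-1})\times_P\operatorname{Spec}\Omega.\]
This is a supersingular abelian variety of dimension $g$.

\begin{thm}\label{t:charp}
Let $\sE$ be a perfect complex on $X_\Omega\times X_\Omega$, and let $1\le i\le g-p$. Suppose that $t_\sE$ acts on $H^i(X_\Omega,\sO)$ and $H^{i+p-1}(X_\Omega,\sO)$ by scalars $m,m'\in\F_p$. Then $m=m'$.
\end{thm}

\begin{proof}
Let $\sX'=\sX\times E^{g-p-1}$ and let $K\in D(P)$ be the direct image of $\sO_{\sX'}$. By the Künneth formula, $Rf_*\sO_\sX[1-i]$ is a direct summand of $K$, since $0\le i-1\le g-p-1$. So Proposition \ref{p:diff} shows that
\begin{equation}\label{eq:dp}
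d_p:E_p^{0,i+p-1}\to E_p^{p,i}
\end{equation}
is nonzero in the hypercohomology spectral sequence of $K(-1)$.

We may assume $\Omega$ finitely generated over $k(P)$. After a finite extension, it is the function field of a smooth projective $k$-variety $S$ with a surjective morphism $h:S\to P$ \cite[Th.~4.1]{dJ}. Extend $\sE$ to a bounded coherent complex on $\sX'_S\times_S\sX'_S$. This scheme is regular, so the extension is perfect, and it defines an endomorphism $t$ of $h^*K$. The cohomology sheaves of $h^*K$ are locally free. Hence $t$ acts by $m$ and $m'$ on those of degrees $i$ and $i+p-1$, because it does so at the generic point.

Since the cohomology sheaves of $K$ are locally free, $h^*$ commutes with its truncations. Therefore the hypercohomology spectral sequence of $h^*(K(-1))$ is that of the filtered complex
\[R\Gamma(P,(\tau_{\le\bullet}K)(-1)\otimes Rh_*\sO_S).\]
By Lemma \ref{l:split}, it contains the spectral sequence of $K(-1)$ as a direct summand. So the differential \eqref{eq:dp} is still nonzero on $S$. It commutes with $t$, which acts by $m'$ on its source and by $m$ on its target. Hence $m=m'$.
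\end{proof}

For Theorem \ref{t2} we need the classical dictionary between curves and homomorphisms. Let $X$ be an abelian variety of dimension $g$, and let $H^*$ be integral Betti or crystalline cohomology. The class
\[\gamma=\ell^{2g-1}/(2g-1)!\]
is integral. As a correspondence, it induces up to sign the duality isomorphism $H^1(X)\simeq H^1(\hat X)^\vee=H^{2g-1}(\hat X)$ \cite[Prop.~1]{beauville}. If $(u,v):C\to X\times\hat X$ is a morphism from a smooth projective curve, the class of $C$ induces $v_*u^*:H^1(X)\to H^{2g-1}(\hat X)$. Through this isomorphism, $v_*u^*$ is $\pm\psi_C^*$, where $\psi_C$ is the composition
\[X=\Pic^0(\hat X)\xrightarrow{v^*}J(C)\xrightarrow{u_*}X.\]
Thus we have the implication
\begin{equation}\label{eq:curves}
n\gamma=\sum_jz_j[C_j]\ \Longrightarrow\ n=\pm\sum_jz_j\psi_{C_j}^*\text{ on }H^1(X).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t2}]
Take $X=X_\Omega$, with $g=p+1$ and $\Omega$ an algebraic closure of $k(P)$. Suppose that an endomorphism $\psi$ factors through a product of Jacobians and acts on $H^1(X,\sO)$ by $m\in\F_p$. By Lemma \ref{l:jac} and Theorem \ref{t:charp} for $i=1$, we have $m=0$. This proves a).

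If $\gamma=\sum z_j[C_j]$ with $z_j\in\Z_p$, choose integers $n_j\equiv z_j\pmod p$. By \eqref{eq:curves}, the endomorphism $\sum n_j\psi_{C_j}$ acts by $\pm1$ on $H^1_{\mathrm{cris}}(X)/p=H^1_{\mathrm{dR}}(X)$, hence on its quotient $H^1(X,\sO)$. This contradicts the above, and proves b).
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s:lift}

We may assume $g\ge p+1$. The coarse moduli space of abelian varieties of type $(1,\dots,1,d)$ is a geometrically irreducible $\Q$-variety. By ``very general'', we mean that the moduli point of $A$ lies over its generic point and that the Hodge group of $A$ is the full symplectic group.

The Lefschetz components of $H^i(A,\Q)$ are then absolutely irreducible and pairwise non-isomorphic. So $\Gamma$ acts on the primitive one by a rational number, which is an integer since $\Gamma$ preserves $H^i(A,\Z)$. Classes of type $(0,i)$ and $(i,0)$ are primitive: this justifies the definition of $m_i(\Gamma)$.

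We proceed in three steps.

\subsubsection*{Step 1: a polarisation}
Let $\Omega_0$ be an algebraic closure of $k(P)$ and $X=X_{\Omega_0}$. We still write $q:X\to E^g$ and $a:E^g\to\hat X$ for the dual isogenies of degree $p$ deduced from \S\ref{s:family}. Put
\[\lambda=a\circ\lambda_0\circ q,\qquad\lambda_0=\diag(d/p,1,\dots,1).\]
This is a polarisation of $X$ of degree $d^2$.

We claim that any integer $e$ which kills $\Ker\lambda$ is divisible by $d$. Indeed, write $e=\varphi\circ\lambda$ with $\varphi:\hat X\to X$. Then $q\varphi a\lambda_0=e$, so
\[q\varphi a=\diag(ep/d,e,\dots,e).\]
Hence $ep/d$ is an integer, and this diagonal endomorphism kills $G$. But $\Lie G$ is the generic line of $\Lie B$, whose first coordinate is nonzero. So $p$ divides $ep/d$, as claimed.

\subsubsection*{Step 2: a lift}
Let $n\ge3$ be prime to $d$. Let $\sM$ be the fine moduli scheme over $\Z_{(p)}$ of abelian varieties of dimension $g$ with a polarisation of degree $d^2$ and a level $n$ structure \cite[Ch.~7]{git}. After choosing a level structure, $(X,\lambda)$ defines a point $x\in\sM$.

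By a theorem of Mumford and Norman-Oort \cite[\S3]{NO}, every polarised abelian variety in characteristic $p$ lifts, with its polarisation, to characteristic $0$. So $x$ lies on a reduced irreducible component $\sM_0$ of $\sM$ whose generic point $\eta$ has characteristic $0$.

Let $(d_1,\dots,d_g)$ be the type of the polarisation at $\eta$, so that $\prod d_j=d$. Its kernel is finite and flat over $\sM_0$. It is killed by $d_g$ at $\eta$, hence everywhere. By Step 1, $d_g=d$, and the type is $(1,\dots,1,d)$. Since $\eta$ is the generic point of a component of $\sM_\Q$, our very general $A$ is the pull-back of the universal abelian scheme along some embedding $\kappa(\eta)\hookrightarrow\C$.

\subsubsection*{Step 3: specialisation}
By Lemma \ref{l:cycle}, there is a perfect complex $\sE$ on $A\times A$ such that $t_\sE$ acts on $H^j(A,\sO)$ by $m_j(\Gamma)$ for all $j$. It is defined over a finitely generated extension $F\subset\C$ of $\kappa(\eta)$. Choose a discrete valuation ring $R$ with fraction field $F$ which dominates $\sO_{\sM_0,x}$ \cite[7.1.7]{ega}, and let $\sA$ be the resulting abelian scheme over $R$.

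Since $\sA\times_R\sA$ is regular, $\sE$ extends to a perfect complex on it. The modules $H^j(\sA,\sO)$ are free and commute with base change. By Lemma \ref{l:formal} a), the extension acts on them by $m_j(\Gamma)$. So its derived restriction to the special fibre acts by $m_j(\Gamma)$ modulo $p$.

Embed $\Omega_0$ and the residue field of $R$ into a common extension $\Omega$ of $\kappa(x)$. Over $\Omega$, the special fibre becomes $X_\Omega$, and Theorem \ref{t:charp} gives the congruence.\qed

\section{Proofs of the corollaries}\label{s:cor}

\subsection{Proof of Corollary \ref{c1}}

The next lemma is the $p$-local form of results in \cite[\S2]{voisin}.

\begin{lemma}\label{l:impl}
We have $(F_p)\Rightarrow(J_p)\Rightarrow(K_p)$. For the first implication, it suffices that $\gamma=\ell^{2g-1}/(2g-1)!$ be algebraic at $p$.
\end{lemma}

\begin{proof}
If $\gamma$ is algebraic at $p$, then $(J_p)$ follows from \eqref{eq:curves}. For a Jacobian $J=J(C)$, the projector $\pi^1_J$ is algebraic: up to sign, it is the push-forward of the Poincaré divisor on $J\times C$, normalised along both factors. The same then holds for a product of Jacobians. If $u\circ v=n_A$ with $v:A\to J$ and $u:J\to A$, we get that $v^*\circ\pi^1_J\circ u^*=n\pi^1_A$ is algebraic.
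\end{proof}

a) If $n\pi^1$ is the class of a cycle $\Gamma$, then $m_1(\Gamma)=n$ and $m_p(\Gamma)=0$. Since $p<g$, Theorem \ref{t1} applies with $i=1$ and gives $p\mid n$. So $(K_p)$ fails, and we conclude by Lemma \ref{l:impl}.

b) Let $\theta$ be a symmetric divisor class which gives the polarisation $\phi:A\to\hat A$. In $CH^*(A)\otimes\Q$ we have $\theta^g/g!=d[0]$ \cite[Prop.~6]{beauville}. Since $p\ge g$, it follows that $e^{\theta}$ and $e^{-\theta}$ come from $CH^*(A)\otimes\Z_{(p)}$. If $\mu$ is the addition of $A$, we have $(1\times\phi)^*\ell=\pm(\mu^*\theta-p_1^*\theta-p_2^*\theta)$, whence
\[d^2e^\ell=(1\times\phi)_*\bigl(\mu^*e^{\pm\theta}\cdot p_1^*e^{\mp\theta}\cdot p_2^*e^{\mp\theta}\bigr).\]
This proves $(F_p)$, hence the two other properties.\qed

\begin{rk}\label{r:ppav}
Take $g=p+1$ and $d=p$, and let $\theta'$ be an ample class on $\hat A$. For $n$ large and divisible by $p$, the class $n\theta+\ell+n\theta'$ is ample on $A\times\hat A$. It is congruent to $\ell$ modulo $p$, so its degree is prime to $p$. Thus $A\times\hat A$ is related by a prime-to-$p$ isogeny to a principally polarised abelian variety, for which $(J_p)$ fails. Its minimal curve class is then not algebraic at $p$, by the proof of \cite[Prop.~2.1]{voisin}. This gives a second proof that the smallest algebraic multiple of the minimal class is unbounded, with dimension $2p+2$ where \cite{ES} has $2p$.
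\end{rk}

\subsection{Proof of Corollary \ref{c2}}

Suppose that $\Gamma=\sum_km_k\pi^k$ is algebraic on $A\times A$, and let $0\le r\le g-p-1$. Specialise $A$ to $A'\times A''$, where $A'$ is very general of dimension $g-r$ and type $(1,\dots,1,d)$, and $A''$ is principally polarised. The class $\Gamma$ remains algebraic.

Let $j:A'\to A'\times A''$ be the inclusion and $s:A'\times A''\to A'$ the projection. Then $s_*\circ\Gamma^*\circ j_*$ is an algebraic self-correspondence of $A'$, which acts on $H^i(A')$ by $m_{i+2r}$. Applying Theorem \ref{t1} to it, for all $r$ and for $1\le i\le g-r-p$, we find
\begin{equation}\label{eq:all}
m_k\equiv m_{k+p-1}\pmod p
\end{equation}
for $1\le k\le2g-2p-1$.

The transpose of $\Gamma$ is $\sum_km_{2g-k}\pi^k$. So \eqref{eq:all} also holds for $p+2\le k\le2g-p$. Since $3p+2\le2g$, it holds for all $k\in[1,2g-p]$.

These relations define a subspace of dimension $p+1$ in $L/pL$. It contains the graphs $\sum_kn^k\pi^k$ for $0\le n<p$, and the transpose $\pi^{2g}$ of the graph of $0$. These $p+1$ elements are linearly independent modulo $p$, so they span the subspace.\qed

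\subsection{Proof of Corollary \ref{c3}}

Let $A$ be as in Theorem \ref{t1}, with $d=(g-1)!$. Write $\sO_K=\Z[\tau]$, with $\tau^2=t\tau-\nu$. Let $\tau$ act on $A\times A$ by $(x,y)\mapsto(y,-\nu x+ty)$. Its eigenspaces on $H^1(A\times A,\C)$ are
\[W_z=\{p_2^*\alpha-z\,p_1^*\alpha\mid\alpha\in H^1(A,\C)\},\qquad z=\tau,\bar\tau.\]
Each of them meets $H^{1,0}$ in dimension $g$, so $A\times A$ is of Weil type.

Let $\alpha_1,\dots,\alpha_{2g}$ be a basis of $H^1(A,\Z)$ whose product is the class of a point. For any $z\in\C$, we have
\[\prod_j(p_2^*\alpha_j-z\,p_1^*\alpha_j)=\sum_iz^i\pi^i.\]
Indeed, both sides are polynomial in $z$, and for $z\in\Z$ both are the class of the graph of $z$. Taking $z=\tau$ and $z=\bar\tau$, we see that the Weil classes are the
\[w(c)=\sum_i\Tr_{K/\Q}(c\tau^i)\,\pi^i,\qquad c\in K.\]
The class $w(c)$ is integral if $c$ lies in the inverse different $\mathfrak{d}^{-1}$.

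Suppose that $p$ does not split in $K$. Then $\tau^p-\tau\notin p\sO_K$, since otherwise $\sO_K/p$ would be a product of copies of $\F_p$. So the linear form $c\mapsto\Tr_{K/\Q}(c(\tau^p-\tau))$ on $\mathfrak{d}^{-1}$ is nonzero modulo $p$. By the Chinese remainder theorem, we may choose $c\in\mathfrak d^{-1}$ on which it is nonzero modulo $p$ for all such $p<g$ at once. If $nw(c)$ is algebraic, Theorem \ref{t1} for $i=1$ shows that all these primes divide $n$.\qed

\subsection{Proof of Corollary \ref{c4}}

a) Let $Z$ be the given cycle and $u:Y\to A$ an Albanese map. The correspondence $\Gamma=(1\times u)_*Z$ acts as $Z^*\circ u^*$. We have $m_1(\Gamma)=n$, and $m_p(\Gamma)=0$ because $H^p(Y,\sO)=0$. So $p\mid n$ by Theorem \ref{t1}. The last claim follows from the weak Lefschetz theorem.

b) Voisin proved the following \cite[Th.~1.11]{voisin}. Suppose that $A$ is Mumford-Tate general, of type $(1,\dots,1,d)$ with $dg$ even. If every Brauer-Severi variety over $A$ has a universal $0$-cycle, then $\pi^1$ is algebraic. This is excluded by Corollary \ref{c1} a).\qed

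\appendix

\section{Open questions}

\subsection{Prime powers}
The cohomology of $\sO$ in characteristic $p$ only sees eigenvalues modulo $p$. The sequences $(n^i)_i$ satisfy further congruences, of Kummer type, modulo higher powers of $p$.

\begin{qn}
For $d$ sufficiently divisible, does $(m_0(\Gamma),\dots,m_{g-1}(\Gamma))$ always lie in the lattice spanned by these sequences?
\end{qn}

\subsection{The remaining primes}
Corollary \ref{c1} leaves two cases open. The first is $p\mid d$ with $g\le p\le 2g$. The second is $p\nmid d$ with $p<g$, where \cite{ES} shows that $(J_p)$ fails for $p\le g/2$. In the first case, Theorem \ref{t1} has no analogue for $p>g$: by a Vandermonde determinant, the graphs of multiplications then realise all of $\Z_{(p)}^{g+1}$.

\begin{qn}
Is every abelian surface a direct factor of a product of Jacobians? Does $(J_p)$ hold for principally polarised abelian varieties when $g<2p$?
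\end{qn}

\subsection{Number fields}
The proof of Theorem \ref{t:charp} uses a complete base of dimension $p$, and says nothing about the fibres of $\sX$ over closed points.

\begin{qn}
Is there an abelian variety over $\bar\Q$ for which $\pi^1$ is not algebraic?
\end{qn}

\end{document}
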